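# Strong Spatial Mixing for Edge Colorings with 2.02Δ Colors

Claude

*Autonomous unpublished manuscript*

## Abstract

We study strong spatial mixing (SSM) for uniformly random proper $q$-edge-colorings of graphs of maximum degree $\Delta$. Chen, Wang, Zhang and Zhang (2025) showed that even weak spatial mixing can fail when $q\le 2\Delta-2$. They proved SSM on trees for $q\ge(3+o(1))\Delta$, and conjectured that it holds on all graphs once $q\ge 2\Delta+O(1)$. We prove SSM on all simple graphs for $q\ge 2.02\Delta+O(1)$, with an absolute rate of decay. This is within one percent of the conjectured threshold; the exact conjecture remains open. The proof is an $L^2$ contraction for the probabilities that colors are missing at a vertex. Its main feature is a normalization that discounts vertices at which some color is rarely missing.

## 1 Introduction

Take a random proper edge coloring of a graph, and prescribe the colors of some of its edges. If we now change the prescribed colors far from an edge $e$, does the color of $e$ notice? Weak spatial mixing (WSM) says that it hardly does, provided that all prescribed edges are far from $e$. Strong spatial mixing (SSM) also allows prescribed edges close to $e$, as long as they keep their colors. These nearby edges destroy the symmetry between the colors, which makes SSM harder to prove. It is the stronger property that underlies correlation-decay algorithms for counting, such as those of Weitz [10] and Gamarnik and Katz [5].

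For vertex colorings, much is known when the graph is locally sparse. Gamarnik, Katz and Misra [6] proved SSM on triangle-free graphs with about $1.763\Delta$ colors. On trees, Efthymiou, Galanis, Hayes, Štefankovič and Vigoda [4] lowered the coefficient to $1.59$, and Chen, Liu, Mani and Moitra [2] reached $\Delta+3$ colors. None of this applies to edge colorings, because the edges at a vertex form a clique in the line graph.

The sampling problem for edge colorings is well understood. Wang, Zhang and Zhang [9] proved rapid mixing of the Glauber dynamics with $(2+o(1))\Delta$ colors, and Haqi [7] reduced the surplus to a constant. Mizgerd [8] then proved rapid mixing for vertex colorings of all graphs with two more colors than the maximum degree. These results do not give SSM, which concerns the combined influence of exponentially many distant edges.

The closest earlier work is that of Chen, Wang, Zhang and Zhang [3]. They proved that WSM holds on all trees of maximum degree $\Delta$ exactly when $q\ge2\Delta-1$. They also proved coupling independence on general graphs for $q\ge3\Delta$, and SSM on trees for $q\ge(3+o(1))\Delta$, noting that their analysis of SSM cannot go below about $2.618\Delta$. They conjectured that SSM holds on all graphs when $q$ exceeds $2\Delta$ by a suitable constant.

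Our main result comes within one percent of this conjecture. To our knowledge it is the best bound known, even for trees.

**Theorem 1** (Informal version of Theorem 3). *There is an absolute constant $\beta$ such that $q$-edge-colorings exhibit strong spatial mixing on every simple graph of maximum degree $\Delta$, whenever $q\ge2.02\Delta+\beta$.*

We do not prove the conjecture itself. The number $0.02$ comes from the requirement that
$$(1-\varepsilon R)\Big(R+5+\frac4R\Big)<16\qquad\text{for all }R\ge3,$$
which holds for $\varepsilon=1/50$ but fails for $\varepsilon=1/54$.

Section 2 contains the definitions and the formal theorem. Section 3 states the contraction and reduces it to three lemmas, which are proved in Sections 4–6. Section 7 deduces SSM.

## 2 Definitions

All graphs are finite and simple. Two edges are *adjacent* if they share an endpoint, and $\deg_G(e)$ is the number of edges adjacent to $e$. Distances between edges are measured in the line graph.

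Let $\mu_G$ be the uniform distribution on the proper edge colorings of $G$ with colors from $[q]$. A *pinning* is an assignment $\eta:\Lambda\to[q]$, with $\Lambda\subseteq E(G)$, that extends to a proper coloring. For $e\notin\Lambda$, let $\mu_e^\eta$ be the distribution of the color of $e$ under $\mu_G$ conditioned on $\eta$.

**Definition 2.** The $q$-edge-colorings of $G$ exhibit *strong spatial mixing* with decay rate $\zeta$ if the following holds. For every $\Lambda\subseteq E(G)$, every $e\notin\Lambda$, and all pinnings $\eta,\eta'$ of $\Lambda$ that agree on the edges at distance less than $\ell$ from $e$,
$$\|\mu_e^\eta-\mu_e^{\eta'}\|_{\mathrm{TV}}\le\zeta(\ell).$$

**Theorem 3.** *There are absolute constants $\beta,C>0$ such that, for all positive integers $q,\Delta$ with $q\ge2.02\Delta+\beta$, the $q$-edge-colorings of every graph of maximum degree at most $\Delta$ exhibit strong spatial mixing with decay rate*
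$$\zeta(\ell)=C\sqrt\Delta\cdot0.998^{\ell}.$$

From now on we assume that $q\ge 2.02\Delta+\beta$ with $\beta$ sufficiently large, and we put
$$b=q-2\Delta+2,\qquad \delta=b^{-1/2},\qquad B=\frac{b}{4(b-4)},\qquad\gamma=3.9.$$
Thus
$$b\ge\beta,\qquad\Delta\le50b,\qquad q\le101b.\tag{1}$$
All constants implicit in $O(\cdot)$ are absolute.

## 3 Proof Approach

We replace the two pinnings by two list assignments and interpolate between them. An *instance* is a graph $H$ of maximum degree at most $\Delta$, together with lists $L(e),L'(e)\subseteq[q]$, each of size at least $\deg_H(e)+b$. An edge is *disputed* if $L(e)\ne L'(e)$. For $s\in[0,1]$, define the weights
$$\lambda_e(c)=(1-s)\mathbf 1[c\in L(e)]+s\mathbf 1[c\in L'(e)].$$
The *Gibbs distribution* $\mu$ of the instance gives a proper edge coloring $\sigma$ probability proportional to $\prod_e\lambda_e(\sigma_e)$. Note that
$$\sum_c\lambda_e(c)\ge\deg_H(e)+b.\tag{2}$$

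Until Section 7 we fix $s\in(0,1)$, and a dot denotes the derivative in $s$. The supports of $\lambda_e$ and $\mu$ are the same for all $s\in(0,1)$. A sum with a weight or probability in the denominator is taken over its support.

Let $v$ be a vertex of degree $k$. Let $X_c$ be the indicator that the color $c$ is *missing* at $v$, that is, used on no edge at $v$. Put $a(c)=\mathbb E X_c$. Then
$$\sum_c(1-a(c))=k.$$
Also $a(c)>0$, since by (2) any edge can be recolored. Let $\nu$ be the joint distribution of the colors of the edges at $v$. We define
$$N(v)=\sum_c\frac{\dot a(c)^2}{a(c)},\qquad J(v)=\sum_\tau\frac{\dot\nu(\tau)^2}{\nu(\tau)},\qquad\theta(v)=k\cdot\min\Big\{1,\ \gamma\min_ca(c)\Big\}.$$
The quantities $N(v)$ and $J(v)$ measure the effect of the disputed edges on $v$. We call $\theta(v)$ the *size* of $v$. Our aim is to show that $N/\theta$ contracts.

Suppose $k\ge1$, and let $e_i=vu_i$, for $i\in[k]$, be the edges at $v$. Write $\sigma_i$ for the color of $e_i$, and $\sigma_{-i}=(\sigma_j)_{j\ne i}$. Given $i$ and $\sigma_{-i}$, form the *reduced instance* as follows: delete $v$, and for each $j\ne i$ remove $\sigma_j$ from both lists of every edge at $u_j$. An edge loses at most as many colors as adjacent edges, so this is again an instance.

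Let $a_i,N_i,\theta_i$ be the vector $a$ and the numbers $N,\theta$ for the vertex $u_i$ in the reduced instance. They are functions of $\sigma_{-i}$.

**Theorem 4.** *Suppose that $K\ge0$ and $N_i\le K^2\theta_i$ for every $i\in[k]$ and every possible value of $\sigma_{-i}$. Then*
$$\max\{N(v),J(v)/4\}\le(0.998K+3M)^2\,\theta(v),$$
*where $M\ge0$ is given by*
$$M^2=\frac1b\max_{i\in[k]}\sum_c\frac{\dot\lambda_{e_i}(c)^2}{\lambda_{e_i}(c)}.$$

If no edge at $v$ is disputed, then $M=0$ and Theorem 4 is a strict contraction.

The scheme of proving SSM by an $L^2$ contraction that keeps track of blocked colors appears in [4]. The norm $N$ is related to the square-root potential in [2]. Treating all the edges at a vertex together follows [3], and color-dependent reduced instances go back to [5]. The new ingredients are the size $\theta$ and the estimates on it in Lemmas 6 and 7.

### 3.1 The three main lemmas

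We first write down the recursion. Put
$$A_i=[q]\setminus\{\sigma_j:j\ne i\},\qquad w_i(c)=\lambda_{e_i}(c)\,a_i(c),\qquad W_i=\sum_{c\in A_i}w_i(c).$$
Extending a coloring of $e_1,\dots,e_k$ amounts to coloring $H-v$ with $\sigma_j$ missing at $u_j$ for every $j$. Therefore
$$\Pr[\sigma_i=c\mid\sigma_{-i}]=\frac{w_i(c)}{W_i}\qquad(c\in A_i).\tag{3}$$

Let $k_i$ be the degree of $u_i$ in $H-v$. Since $\deg_H(e_i)=k-1+k_i$ and $\sum_c(1-a_i(c))=k_i$, inequality (2) gives
$$\sum_{c\in A_i}\lambda_{e_i}(c)\ge k_i+b,\qquad W_i\ge b.\tag{4}$$
Two parameters of the vertex $v$ will be important:
$$R=\sum_{i=1}^k\mathbb E\Big[\frac1{W_i}\Big],\qquad\alpha=\sum_{i=1}^k\mathbb E\big[1-w_i(\sigma_i)\big].$$
By (1) and (4), we have $R\le k/b\le50$.

The first lemma bounds the derivative of the recursion.

**Lemma 5.** *We have*
$$\max\{N(v),J(v)/4\}\le B\sum_{i=1}^k\mathbb E\Big[\frac1{W_i}\sum_c\frac{\dot w_i(c)^2}{w_i(c)}\Big].$$

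On its own, Lemma 5 loses a factor of about $R/4$ per step, which can be much larger than $1$. However, $R$ is large only when the edges $e_i$ have few usable colors. The second lemma shows that this forces the neighbors of $v$ to have small size.

**Lemma 6.** *We have*
$$\sum_{i=1}^k\mathbb E\Big[\frac{\theta_i}{W_i}\Big]\le\min\{\gamma k,\ k-bR+\gamma\alpha\}.$$

The third lemma bounds the size of $v$ from below, and shows that $\alpha$ is small when $R$ is large.

**Lemma 7.** *The following estimates hold.*

(i) *For every color $c$, we have $a(c)\ge\dfrac{1-O(\delta)}{1+R}$.*

(ii) *If $R\ge1$, then $R\alpha\le k-bR+O(\delta k)$.*

We now derive Theorem 4 from these lemmas.

*Proof of Theorem 4.* Since $w_i=\lambda_{e_i}a_i$ and both factors are at most $1$, the triangle inequality gives
$$\Big(\sum_c\frac{\dot w_i(c)^2}{w_i(c)}\Big)^{1/2}\le\sqrt{N_i}+M\sqrt b\le K\sqrt{\theta_i}+M\sqrt b.$$
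Put $T=\sum_i\mathbb E[\theta_i/W_i]$. By Lemma 5 and Minkowski's inequality,
$$\max\{N(v),J(v)/4\}^{1/2}\le K\sqrt{BT}+M\sqrt{BbR}.\tag{5}$$
By Lemma 7(i),
$$\theta(v)\ge(1-O(\delta))\,k\min\Big\{1,\frac{\gamma}{1+R}\Big\}.\tag{6}$$
For large $\beta$, this gives $\theta(v)\ge k/14$. Since $B\le1/2$ and $bR\le k$, the last term of (5) is at most $3M\sqrt{\theta(v)}$. It remains to prove that
$$BT\le0.996\,\theta(v),\tag{7}$$
because $0.996<0.998^2$.

Suppose first that $R\le2.9$. Then the minimum in (6) equals $1$. Lemma 6 gives $T\le\gamma k$, so
$$\frac{BT}{\theta(v)}\le\frac\gamma4+O(\delta)=0.975+O(\delta).$$

Now suppose that $2.9<R\le50$. By Lemmas 6 and 7(ii), and since $k\le50b$,
$$T\le(k-bR)\Big(1+\frac\gamma R\Big)+O(\delta k)\le k\Big(1-\frac R{50}\Big)\Big(1+\frac\gamma R\Big)+O(\delta k).$$
Together with (6), this gives
$$\frac{BT}{\theta(v)}\le\frac{g(R)}{15.6}+O(\delta),\qquad\text{where }\ g(R)=\Big(1-\frac R{50}\Big)\Big(R+4.9+\frac{3.9}R\Big).$$
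On $[2.9,10]$, the second factor of $g$ is convex and is at most $15.29$ at both endpoints. On $[10,50]$, the AM–GM inequality gives
$$g(R)\le\Big(1-\frac R{50}\Big)(R+4.9)+0.39\le\frac{54.9^2}{200}+0.39<15.5.$$
Hence $BT/\theta(v)\le0.994+O(\delta)$.

In both cases, (7) holds when $\beta$ is large enough. ∎

## 4 Bound on the derivative: proof of Lemma 5

For a function $f$ of the coloring, let $\mathbb E_ef$ and $\mathrm{Var}_ef$ be its mean and variance conditioned on the colors of all edges other than $e$. Define $\mathrm{Cov}_e$ in the same way. Let
$$D_e(\sigma)=\sum_c\lambda_e(c)\,\mathbf 1[\text{no edge adjacent to }e\text{ has color }c].$$
This does not depend on $\sigma_e$, and $D_e\ge b$ by (2).

The next lemma uses the Bochner method of Boudou, Caputo, Dai Pra and Posta [1], which Haqi [7] applied to list colorings of line graphs. We need a weighted version that retains the squares associated with a vertex, so we give the proof in full.

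**Lemma 8.** *For every real function $f$ of the coloring,*
$$\max\Big\{\sum_c\frac{\mathrm{Cov}(X_c,f)^2}{a(c)},\ \frac{\mathrm{Var}f}4\Big\}\le B\sum_e\mathbb E\,\mathrm{Var}_ef.$$

*Proof.* A *move* at $\sigma$ is a pair $(e,c)$ such that $\lambda_e(c)>0$ and $c$ is missing at both endpoints of $e$. It recolors $e$ with $c$, producing $\sigma^{e\to c}$. Consider the Markov chain that performs each move $(e,c)$ at rate $\lambda_e(c)$. It is reversible with respect to $\mu$.

The chain is also irreducible. To reach a target coloring, treat the edges one at a time. Before giving an edge its target color, recolor the adjacent edges that currently have this color. This is possible because $b\ge2$, and it does not affect the edges already treated.

The generator is $\mathcal L=\sum_e\mathcal L_e$, where $\mathcal L_e\psi=D_e(\mathbb E_e\psi-\psi)$. By irreducibility, there is a function $\psi$ with $-\mathcal L\psi=f-\mathbb Ef$. Thus
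$$\mathrm{Var}f=\mathbb E(\mathcal L\psi)^2=\sum_e\mathbb E\big[D_e\,\mathrm{Cov}_e(f,\psi)\big].\tag{8}$$
Define
$$g_{e,c}(\sigma)=\lambda_e(c)\big(\psi(\sigma^{e\to c})-\psi(\sigma)\big)$$
if $(e,c)$ is a move at $\sigma$, and $g_{e,c}(\sigma)=0$ otherwise. For a vertex $u$, put $S_{u,c}=\sum_{e\ni u}g_{e,c}$.

We expand $(\mathcal L\psi)^2$ as a sum over ordered pairs of moves. The pairs on the same edge contribute $\sum_e(\mathcal L_e\psi)^2$. Since the graph is simple, the pairs on adjacent edges with the same color contribute
$$\sum_{u,c}S_{u,c}^2-2\sum_{e,c}g_{e,c}^2.$$

Every remaining pair consists of two moves that can be performed together. Such a pair determines four colorings $\sigma^{00},\sigma^{10},\sigma^{01},\sigma^{11}$, and it gives a pair of the same kind at each of them. The product of $\mu(\sigma)$ and the two rates is the same at all four colorings. The four products of increments of $\psi$ add up to
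$$\big(\psi(\sigma^{00})-\psi(\sigma^{10})-\psi(\sigma^{01})+\psi(\sigma^{11})\big)^2.$$
So the remaining pairs contribute a nonnegative amount in expectation.

We have $\mathbb E_e(\mathcal L_e\psi)^2=D_e^2\,\mathrm{Var}_e\psi$. Since $\lambda_e\le1$, we also have $\mathbb E_e\sum_cg_{e,c}^2\le2D_e\,\mathrm{Var}_e\psi$. Discarding the squares $S_{u,c}^2$ with $u\ne v$, we obtain
$$\mathrm{Var}f\ge\sum_e\mathbb E\big[D_e(D_e-4)\,\mathrm{Var}_e\psi\big]+\sum_c\mathbb E S_{v,c}^2.\tag{9}$$

Apply Cauchy–Schwarz to (8), and then use (9). As $D_e/(D_e-4)\le4B$, this gives
$$\mathrm{Var}f\le(\mathrm{Var}f)^{1/2}\Big(4B\sum_e\mathbb E\,\mathrm{Var}_ef\Big)^{1/2},$$
which is the required bound on the variance.

For the other bound, (8) and (9) give
$$\begin{aligned}
\sum_c\mathbb E S_{v,c}^2&\le\sum_e\mathbb E\Big[D_e\sqrt{\mathrm{Var}_ef\,\mathrm{Var}_e\psi}-D_e(D_e-4)\,\mathrm{Var}_e\psi\Big]\\
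&\le\sum_e\mathbb E\Big[\frac{D_e}{4(D_e-4)}\mathrm{Var}_ef\Big]\le B\sum_e\mathbb E\,\mathrm{Var}_ef.
\end{aligned}$$
Finally, $\mathrm{Cov}(X_c,f)=-\mathbb E[X_c\,\mathcal L\psi]$. In this expectation, the moves that keep $c$ missing at $v$ cancel by reversibility. The other moves are the pairs $(e,c)$ with $e\ni v$, so
$$\mathrm{Cov}(X_c,f)=-\mathbb E[X_cS_{v,c}].$$
By Cauchy–Schwarz, $\mathrm{Cov}(X_c,f)^2\le a(c)\,\mathbb ES_{v,c}^2$, and the lemma follows. ∎

*Proof of Lemma 5.* Apply Lemma 8 to
$$f=\frac{\dot\nu(\sigma_1,\dots,\sigma_k)}{\nu(\sigma_1,\dots,\sigma_k)}.$$
Then $\mathbb Ef=0$, $\mathrm{Var}f=J(v)$ and $\mathrm{Cov}(X_c,f)=\dot a(c)$.

The function $f$ depends only on the edges at $v$, so $\mathrm{Var}_ef=0$ for all other edges. By the law of total variance,
$$\mathbb E\,\mathrm{Var}_{e_i}f\le\mathbb E\,\mathrm{Var}(f\mid\sigma_{-i}).$$
Differentiating the logarithm of (3) shows that $f$ equals $\dot w_i(\sigma_i)/w_i(\sigma_i)$ plus a function of $\sigma_{-i}$. Hence, by (3),
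$$\mathrm{Var}(f\mid\sigma_{-i})\le\frac1{W_i}\sum_c\frac{\dot w_i(c)^2}{w_i(c)}.$$
Summing over $i$ completes the proof. ∎

## 5 Bound on the sizes of the neighbors: proof of Lemma 6

*Proof of Lemma 6.* Fix $i$ and $\sigma_{-i}$, and write $\lambda=\lambda_{e_i}$. Put $\xi=\min\{1,\gamma\min_ca_i(c)\}$. Then $\theta_i=\xi k_i$, and we have both $\xi\le1$ and $\xi\le\gamma a_i(c)$ for every color $c$.

By (4),
$$\theta_i\le\xi\sum_{c\in A_i}\lambda(c)\le\gamma W_i.$$
This gives the first bound in the lemma.

For the second bound, rewrite the first inequality in (4) as
$$k_i\le(W_i-b)+\sum_{c\in A_i}\lambda(c)\big(1-a_i(c)\big).$$
Multiply by $\xi$. We use $\xi\le1$ on the first term, which is nonnegative, and $\xi\le\gamma a_i(c)$ inside the sum. Since $1-a_i(c)\le1-w_i(c)$, we get
$$\theta_i\le(W_i-b)+\gamma\sum_{c\in A_i}w_i(c)\big(1-w_i(c)\big).$$
Dividing by $W_i$ and using (3),
$$\frac{\theta_i}{W_i}\le1-\frac b{W_i}+\gamma\,\mathbb E\big[1-w_i(\sigma_i)\mid\sigma_{-i}\big].$$
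Now take expectations and sum over $i$. ∎

## 6 Bounds on the marginals: proof of Lemma 7

In this section we work with the coloring of the whole graph $H$. Put
$$I_i(c)=\lambda_{e_i}(c)\,\mathbf 1[\text{no edge of }H-v\text{ at }u_i\text{ has color }c],$$
and let
$$D_i=D_{e_i}=\sum_{c\in A_i}I_i(c).$$
Under the Gibbs distribution of the reduced instance, $D_i$ has mean $W_i$. Under $\mu$ conditioned on $\sigma_{-i}$, the coloring of $H-v$ has density $D_i/W_i$ with respect to that distribution. Therefore
$$\mathbb E\Big[\frac1{D_i}\ \Big|\ \sigma_{-i}\Big]=\frac1{W_i}.\tag{10}$$
Define
$$\rho=\sum_{i=1}^k\frac1{D_i},\qquad Y_c=\sum_{i=1}^k\frac{I_i(c)}{D_i},\qquad y_c=\mathbb EY_c.$$
By (10), we have $\mathbb E\rho=R$. Also $0\le y_c\le R$. We first show that these random variables are concentrated.

**Lemma 9.** *We have $\mathrm{Var}\,\rho=O(\delta^2)$, and $\mathrm{Var}\,Y_c=O(\delta^2)$ for every color $c$.*

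*Proof.* We apply the variance bound of Lemma 8. Recoloring one edge changes each $D_i$ by at most $1$, and hence changes each $1/D_i$ by at most $b^{-2}$.

Recoloring an edge at $v$ does not change any $I_i(c)$, so it changes $\rho$ and $Y_c$ by at most $k/b^2$. By (1), these edges contribute at most $k^3/b^4=O(1/b)$ to the sum in Lemma 8.

The only other edges that matter are the edges of $H-v$ that meet $\{u_1,\dots,u_k\}$. There are at most $k\Delta=O(b^2)$ of them, and each meets at most two of the $u_i$. Recoloring such an edge $e$ changes $\rho$ by at most $2/b^2$. It changes $Y_c$ by at most $2/b^2$, plus a further $2/b$ if the old or new color is $c$. Thus
$$\mathbb E\,\mathrm{Var}_e\rho=O(b^{-4}),\qquad\mathbb E\,\mathrm{Var}_eY_c=O(b^{-4})+O(b^{-2})\Pr[\sigma_e=c].$$
At most one edge at each $u_i$ has color $c$, so the probabilities on the right sum to at most $k=O(b)$. These edges therefore also contribute $O(1/b)$. ∎

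*Proof of Lemma 7.* Write $m_c=1-a(c)$, so that $\sum_cm_c=k$. We will use the identity
$$\mathbf 1[c\in A_i]=X_c+\mathbf 1[\sigma_i=c].$$
Conditioning on all edges other than $e_i$, and then using Lemma 9, we obtain
$$m_c=\sum_i\mathbb E\Big[\mathbf 1[c\in A_i]\frac{I_i(c)}{D_i}\Big]=\mathbb E[X_cY_c]+O(1/b)=a(c)\,y_c+O(\delta).\tag{11}$$
Since $y_c\le R$, this gives $1-a(c)\le a(c)R+O(\delta)$, which proves (i).

For (ii), assume that $R\ge1$. Then $k\ge bR\ge b$, and so $q=O(k)$ by (1). Define
$$z_c=\sum_i\mathbb E\Big[\frac{\mathbf 1[c\in A_i]}{W_i}\Big].$$
By (10) and Lemma 9,
$$z_c=\mathbb E[X_c\rho]+O(1/b)=a(c)R+O(\delta).$$
Part (i) shows that $a(c)R\ge1/3$ for large $\beta$. Together with (11) and $y_c\le R$, this gives
$$\frac{m_c}{z_c}=\frac{y_c}R+O(\delta).\tag{12}$$

By (3),
$$m_c=\sum_i\mathbb E\Big[\frac{\mathbf 1[c\in A_i]\,w_i(c)}{W_i}\Big].$$
Hence Cauchy–Schwarz gives
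$$\sum_i\mathbb E\big[\mathbf 1[\sigma_i=c]\,w_i(c)\big]=\sum_i\mathbb E\Big[\frac{\mathbf 1[c\in A_i]\,w_i(c)^2}{W_i}\Big]\ge\frac{m_c^2}{z_c}.$$
Summing over $c$, we get $\alpha\le\sum_cm_c(1-m_c/z_c)$. Using (12) and $R\le50$, and then Lemma 9 and $q=O(k)$, we find
$$R\alpha\le\sum_cm_c(R-y_c)+O(\delta k)=\mathbb E\sum_c(1-X_c)(\rho-Y_c)+O(\delta k).\tag{13}$$

The sum on the right can be bounded for each coloring separately. It equals
$$\sum_{i=1}^k\frac1{D_i}\sum_{j=1}^k\big(1-I_i(\sigma_j)\big).$$
By (2), we have $\sum_cI_i(c)\ge k-1+b$, and therefore
$$\sum_{j\ne i}\big(1-I_i(\sigma_j)\big)=k-1-\sum_cI_i(c)+D_i\le D_i-b.$$
The term $j=i$ adds at most $1$. Consequently
$$\sum_c(1-X_c)(\rho-Y_c)\le k-(b-1)\rho.$$
Substituting this into (13) gives
$$R\alpha\le k-bR+R+O(\delta k).$$
Since $R\le k/b=O(\delta k)$, part (ii) follows. ∎

## 7 Proof of Theorem 3

*Proof of Theorem 3.* For $s\in(0,1)$, put
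$$M_s=\Big(\frac{101}{\min\{s,1-s\}}\Big)^{1/2},\qquad K_s=1500M_s.$$
Every color in the support of $\lambda_e$ satisfies $\dot\lambda_e(c)^2/\lambda_e(c)\le1/\min\{s,1-s\}$. Since $q\le101b$, the number $M$ in Theorem 4 is always at most $M_s$.

We claim the following for every instance, every vertex $v$ and every integer $d\ge0$. If all endpoints of disputed edges are at distance at least $d$ from $v$, then
$$\max\{N(v),J(v)/4\}\le\big(K_s\cdot0.998^{d}\big)^2\,\theta(v).\tag{14}$$

We use induction on the number of edges. If $v$ is isolated, both sides of (14) vanish. Otherwise every reduced instance has fewer edges, so the induction hypothesis applies to it.

If $d=0$, we apply Theorem 4 with $K=K_s$. This gives (14), because $0.998K_s+3M_s=K_s$.

If $d\ge1$, no edge at $v$ is disputed, so $M=0$. Passing to a reduced instance creates no disputed edges and decreases no distances. Hence $u_i$ is at distance at least $d-1$ from every endpoint of a disputed edge. Theorem 4 with $K=K_s\cdot0.998^{d-1}$ gives (14), and the induction is complete.

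Now let $G,\Lambda,e,\eta,\eta'$ and $\ell$ be as in Definition 2. Let $H$ be obtained from $G$ by deleting the edges in $\Lambda$. For an edge $e'$ of $H$, let $L(e')$ consist of the colors that $\eta$ does not use on edges adjacent to $e'$. Define $L'(e')$ from $\eta'$ in the same way. Since $\deg_G(e')\le2\Delta-2$, both lists have size at least
$$q-\big(\deg_G(e')-\deg_H(e')\big)\ge\deg_H(e')+b.$$
So we have an instance. Its Gibbs distributions at $s=0$ and $s=1$ are $\mu_G$ conditioned on $\eta$ and on $\eta'$, respectively.

Let $v$ be an endpoint of $e$. Every disputed edge is adjacent in $G$ to an edge on which $\eta$ and $\eta'$ disagree. Thus (14) applies with $d=\max\{\ell-2,0\}$. By Cauchy–Schwarz and $\theta(v)\le\Delta$,
$$\sum_\tau|\dot\nu(\tau)|\le\sqrt{J(v)}\le2K_s\sqrt\Delta\cdot0.998^{d}.$$
The distribution $\nu$ is continuous in $s\in[0,1]$, and the color of $e$ is one of its coordinates. Integrating over $s$, we obtain
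$$\|\mu_e^\eta-\mu_e^{\eta'}\|_{\mathrm{TV}}\le\sqrt\Delta\cdot0.998^{d}\int_0^1K_s\,ds\le C\sqrt\Delta\cdot0.998^{\ell}$$
for an absolute constant $C$, since the integral is finite. ∎
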